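# Khintchine's theorem on manifolds without monotonicity: the convergence case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the convergence case of Khintchine's theorem holds on every smooth non-degenerate planar curve with no monotonicity assumption on the approximating function. This answers questions of Simmons and of Huang. The same is proved for all smooth non-degenerate $d$-dimensional submanifolds of $\mathbb R^n$ with $n\le 7d-3$. In particular it holds for all those of codimension at most three. In arbitrary codimension, it holds for every connected non-degenerate analytic manifold whose projections to subspaces of dimension greater than $(6n+4)/7$ are not curves. The results are inhomogeneous and have a Hausdorff measure refinement.

## 1. Introduction

### 1.1 Monotonicity in simultaneous approximation

Write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the distance to the nearest integer point and $\lambda_d$ for Lebesgue measure on $\mathbb R^d$. Let $n\ge2$. For $\psi:\mathbb N\to[0,\infty)$ and $\gamma\in\mathbb R^n$, put
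$$W_n(\psi,\gamma)=\{\xi\in\mathbb R^n:\|q\xi-\gamma\|<\psi(q)\text{ for infinitely many }q\in\mathbb N\}.$$
The Borel–Cantelli Lemma shows that this set is null whenever
$$\sum_{q=1}^\infty\psi(q)^n<\infty. \tag{1.1}$$
Here $\psi$ is arbitrary. It may, for instance, be supported on any set of denominators.

On a submanifold $\mathcal M\subset\mathbb R^n$ the corresponding statement is much harder, because it depends on the rational points lying near $\mathcal M$. Following Simmons [Si], we say that $\mathcal M$ is of *strong Khintchine type for convergence* if $\mathcal M\cap W_n(\psi,\gamma)$ is null in $\mathcal M$ for every $\gamma$ and every $\psi$ satisfying (1.1), monotonic or not.

We take $\mathcal M=f(U)$, where $U\subset\mathbb R^d$ is open and $f:U\to\mathbb R^n$ is a smooth ($C^\infty$) immersion. The map $f$ is *non-degenerate at $x$* if its partial derivatives of positive order at $x$ span $\mathbb R^n$. We call $\mathcal M$ *non-degenerate* if this holds for almost every $x$.

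### 1.2 Background and our results

For monotonic $\psi$, Khintchine's theorem on non-degenerate manifolds appears as a conjecture in the thesis of Süess [Su, §3.1]. It has since been proved, but much less is known for general $\psi$.

* *Monotonic functions.* The convergence case is due to Vaughan and Velani [VV] for planar curves and to Beresnevich and Yang [BY] in general. For the divergence case, see [BDV], [Be], [BD]. The convergence proofs count rational points with all denominators up to a given size at once, which is why monotonicity is needed.
* *Strongly curved manifolds.* Strong Khintchine type for convergence was established under conditions on the second derivatives in [DRV], [BVVZ] and [Si]. The most general result [Si] requires one of two hypotheses. Either the Hessian has rank at least two in every normal direction, or it is non-zero in every normal direction and $n\le 2d-2$. No curve satisfies either.
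* *Curves.* Simmons [Si] asked whether non-degenerate planar curves are of strong Khintchine type for convergence. Huang [Hu] treated the standard parabola, with $\gamma=0$, using Gauss sums and Burgess's bound; see also [GK]. He asked whether the same holds for the unit circle and for irrational parabolas, and whether any non-degenerate planar curve is a counterexample.
* *Degenerate manifolds.* Some curvature is needed. Proper affine coordinate subspaces of positive dimension, which are studied in [RSS] and [Su], are never of strong Khintchine type for convergence [Ji].

For $k\in\mathbb R^n$ write $f_k=k\cdot f$. Let $\nu(x)$ be the largest dimension of a subspace $V\subset\mathbb R^n$ such that $df_k\wedge df_{k'}$ vanishes to infinite order at $x$ for all $k,k'\in V$. Informally, $\nu(x)$ is the largest dimension in which $\mathcal M$ projects to a curve. The linear map $k\mapsto df_k(x)$ has a kernel of dimension $n-d$ and has rank at most one on such a $V$. Hence
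$$\nu(x)\le n-d+1. \tag{1.2}$$

**Theorem 1.1.** *Let $\mathcal M$ be smooth and non-degenerate, and suppose that $7\nu(x)\le 6n+4$ for almost every $x$. Then $\mathcal M$ is of strong Khintchine type for convergence.*

By (1.2) and the identity theorem for analytic functions, we obtain the following.

**Corollary 1.2.** *The following manifolds are of strong Khintchine type for convergence.*

1. *Every smooth non-degenerate $d$-dimensional submanifold of $\mathbb R^n$ with $n\le 7d-3$. This includes all smooth non-degenerate curves in $\mathbb R^2$, $\mathbb R^3$ and $\mathbb R^4$, and all smooth non-degenerate manifolds of codimension at most three.*
2. *Every connected analytic submanifold of $\mathbb R^n$, not contained in a hyperplane, whose orthogonal projection to each subspace of dimension greater than $(6n+4)/7$ has rank at least two somewhere.*

*Remark.* The case $n=2$ settles the question of Simmons and the three questions of Huang for smooth curves. Curves in $\mathbb R^n$ with $n\ge5$ are not covered; see Section 6.

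Theorem 1.1 comes from an estimate that is uniform in the set of denominators. Put
$$E_q(\delta)=\{x\in U:\|qf(x)-\gamma\|<\delta\}.$$

**Theorem 1.3.** *Under the hypotheses of Theorem 1.1, almost every point of $U$ has an open neighbourhood $B$ and a constant $c\in(0,1)$ such that*
$$\lambda_d\Big(B\cap\bigcup_{q\in\mathcal S}E_q(\delta)\Big)\ll\delta^n\,\#\mathcal S+Q^{-c},$$
*uniformly for $Q\ge1$, $\delta>0$, $\gamma\in\mathbb R^n$ and all sets $\mathcal S\subset[Q,2Q]\cap\mathbb N$.*

**Corollary 1.4.** *Let $B$ and $c$ be as in Theorem 1.3, and let $d-c/2<s\le d$. For any $\gamma$ and any $\psi:\mathbb N\to[0,\infty)$,*
$$\sum_{q=1}^\infty q^{d-s}\psi(q)^{n-d+s}<\infty\quad\Longrightarrow\quad\mathcal H^s\big(\{x\in B:f(x)\in W_n(\psi,\gamma)\}\big)=0.$$

### 1.3 Outlook

As in [BVVZ] and [Si], we linearise $f$ and expand in a Fourier series. The frequencies that survive are the integer vectors $k$ with $|k|\le1/\delta$ for which $f_k$ almost has a critical point. We do not estimate their contribution for each $q$ separately. By the large sieve, it suffices to show that the *critical values* of the functions $f_k$ rarely collide modulo one. This is Proposition 4.1, the main new step.

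A collision is a short vector in a lattice attached to a pair of points of $\mathcal M$. We freeze one point and average over the other, using an inequality of the kind introduced by Eskin, Margulis and Mozes [EMM]. This moves the problem to a scale at which the two points can be treated separately. There it is enough that each point is generic, and the non-generic points are discarded by quantitative non-divergence. The division into generic and special points is due to [BY], and it was combined with Fourier analysis in [SST].

Section 2 contains the auxiliary results, Section 3 constructs the generic set, Section 4 counts collisions and Section 5 completes the proofs.

## 2. Preliminary results

### 2.1 Results on lattices

We write $|\cdot|_2$ for Euclidean norms, including those on exterior powers. For a discrete subgroup $\Lambda$ of a Euclidean space, $\operatorname{covol}(\Lambda)$ is its covolume in its own span, with $\operatorname{covol}(\{0\})=1$. Let
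$$\alpha(\Lambda)=\max_{\Gamma\le\Lambda}\operatorname{covol}(\Gamma)^{-1}.$$
Minkowski's Second Theorem gives, for fixed $C>0$,
$$\#\{v\in\Lambda:|v|_2\le C\}\asymp\alpha(\Lambda), \tag{2.1}$$
with constants depending only on $C$ and the rank. Two discrete groups are *$K$-equivalent* if one is mapped onto the other by a linear map that changes lengths in their spans by a factor of at most $K$.

Suppose that $H$ is linear with $|Hv|_2\ge|v|_2/J$ for all $v$. Let $\Gamma$ be a group of integer vectors of rank $i$, and let $v_1,\dots,v_j$ be orthonormal vectors in its span. Completing them to an orthonormal basis and using $\operatorname{covol}(\Gamma)\ge1$, we get
$$\operatorname{covol}(H\Gamma)\ge J^{j-i}\,|Hv_1\wedge\dots\wedge Hv_j|_2. \tag{2.2}$$

**Theorem 2.1** (Kleinbock–Margulis). *Given $d,N,L$, there are $C,\vartheta>0$ with the following property. Let $H(x)$, $x\in\mathbb R^d$, be injective linear maps from $\mathbb R^N$ to a Euclidean space, whose entries are polynomials in $x$ of degree at most $L$. Let $\mathfrak B$ be a cube and $b>0$, and suppose that*
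$$\sup_{x\in\mathfrak B}\operatorname{covol}(H(x)\Gamma)\ge b^{\operatorname{rank}\Gamma}$$
*for every primitive subgroup $\Gamma\le\mathbb Z^N$. Then, for $0<\theta\le1$, the set of $x\in\mathfrak B$ for which $H(x)\mathbb Z^N$ has a non-zero vector shorter than $\theta b$ has measure at most $C\theta^{\vartheta}\lambda_d(\mathfrak B)$.*

This is [KM, Theorem 5.2] applied to $b^{-1}(H^TH)^{1/2}$. The squared covolumes are polynomials of bounded degree, so the required goodness follows from [BKM, Lemma 3.2].

Now let $r\in\{2,3\}$ and $\kappa=r(r-1)/2-1$. Thus $\kappa=0$ if $r=2$, and $\kappa=2$ if $r=3$. Consider $E=\mathbb R^{r+1}\oplus\mathbb R^p$, where $e_0,\dots,e_r$ is the standard basis of the first summand. Define $X$ by $Xe_j=e_{j-1}$ for $j\ge1$, with $X=0$ on $e_0$ and on $\mathbb R^p$. Put $u_s=\exp(sX)$. For $S\ge2$, let $h_Se_j=S^{1-j}e_j$, with $h_S$ the identity on $\mathbb R^p$.

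**Lemma 2.2.** *For every non-zero $\omega\in\bigwedge E$,*
$$\int_0^1\frac{ds}{|h_Su_s\omega|_2}\ll_p\frac{S^\kappa\log S}{|\omega|_2}.$$

*Proof.* Say that a vector has weight $j$ if $h_S$ multiplies it by $S^j$. The weight spaces are orthogonal, and $X$, acting as a derivation, raises weights by one. The least weight is $-\kappa-1$. Its weight space is spanned by the vectors
$$e_2\wedge\dots\wedge e_r\wedge\zeta\qquad\text{and}\qquad e_1\wedge e_2\wedge\dots\wedge e_r\wedge\zeta,\qquad \zeta\in\textstyle\bigwedge\mathbb R^p.$$
On these, $X$ replaces the first factor by $e_1$ and $e_0$ respectively. So $X$ is isometric on this space.

Let $|\omega|_2=1$, and let $\omega_-$ and $\omega_0$ be its components of weights $-\kappa-1$ and $-\kappa$. The corresponding components of $u_s\omega$ are $\omega_-$ and $\omega_0+sX\omega_-$. There is $c_0>0$ such that $|u_s\omega|_2\ge c_0$ for $0\le s\le1$.

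If $|\omega_-|_2\le c_0/2$, then $|h_Su_s\omega|_2\ge S^{-\kappa}c_0/2$. Otherwise, let $s_0\in\mathbb R$ minimise $|\omega_0+sX\omega_-|_2$. Then
$$|h_Su_s\omega|_2\gg S^{-\kappa}\max\{S^{-1},|s-s_0|\}.$$
Integration gives the claim in both cases. ∎

The next argument follows the method of [EMM, §5].

**Lemma 2.3.** *For each $S\ge2$ there is a function $\Phi$ on the discrete subgroups of $E$ such that:*

1. *$\Phi\asymp_{S,p}\alpha$;*
2. *$\Phi(\Lambda')\le K^{\dim E}\Phi(\Lambda)$ whenever $\Lambda$ and $\Lambda'$ are $K$-equivalent;*
3. *$\int_0^1\Phi(h_Su_s\Lambda)\,ds\ll_p S^\kappa(\log S)\,\Phi(\Lambda)$.*

*Proof.* Choose $\beta\in(0,1)$, depending on $S$ and $p$, such that $|h_Su_s\omega|_2\ge\beta|\omega|_2$ for all $\omega$ and $0\le s\le1$. For $\Gamma$ of rank $i$, put $\phi(\Gamma)=\beta^{i(\dim E-i)}/\operatorname{covol}(\Gamma)$. Let $\Phi(\Lambda)$ be the maximum of $\phi$ over the primitive subgroups of $\Lambda$. The first two properties are clear.

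Let $\Gamma_1,\Gamma_2$ be primitive subgroups, neither containing the other. Their ranks exceed that of $\Gamma_1\cap\Gamma_2$ by some $a_1,a_2\ge1$. The standard inequality
$$\operatorname{covol}(\Gamma_1\cap\Gamma_2)\operatorname{covol}(\Gamma_1+\Gamma_2)\le\operatorname{covol}(\Gamma_1)\operatorname{covol}(\Gamma_2)$$
gives
$$\phi(\Gamma_1)\phi(\Gamma_2)\le\beta^{2a_1a_2}\phi(\Gamma_1\cap\Gamma_2)\phi(\Gamma_1+\Gamma_2)\le\beta^2\Phi(\Lambda)^2.$$
So the primitive subgroups with $\phi(\Gamma)>\beta\Phi(\Lambda)$ form a chain, which has at most $\dim E+1$ members. Every other primitive subgroup satisfies $\phi(h_Su_s\Gamma)\le\Phi(\Lambda)$. Apply Lemma 2.2 to each member of the chain and add the results. ∎

### 2.2 Local coordinates

We use coordinates $x=(t,y)\in\mathbb R\times\mathbb R^{d-1}$, omitting $y$ when $d=1$. Wronskians are taken with respect to $t$. The first part of the next proof is a form of Sprindžuk's fibering argument.

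**Lemma 2.4.** *Let $\mathcal M$ be non-degenerate. For almost every $x_0\in U$ there are smooth coordinates $(t,y)$, a cube $B$ centred at $x_0$ and $l\in\mathbb N$ such that the following hold, with $\nu=\max\{2,\nu(x_0)\}$.*

* **(A1)** *For each $k\ne0$ there is $1\le j\le n$ such that $|\partial_t^jf_k|\gg|k|$ throughout $3B$.*
* **(A2)** *If $k_1,\dots,k_j$ are orthonormal, then the absolute value of the Wronskian of the functions $\partial_tf_{k_i}$ has supremum $\gg\rho^l$ on every cube of side $\rho$ in $3B$. The same holds for the functions $m_i+f_{k_i}$ when the vectors $(m_i,k_i)\in\mathbb R^{n+1}$ are orthonormal.*
* **(A3)** *Every subspace of $\mathbb R^n$ of dimension greater than $\nu$ contains orthonormal vectors $k,k'$ such that $|\nabla f_k\wedge\nabla f_{k'}|_2$ has supremum $\gg\rho^l$ on every such cube.*

*Proof.* Suppose that $f$ is non-degenerate at the origin. Filtering by order of vanishing, we find a basis $F_1,\dots,F_n$ of the space of functions $f_k-f_k(0)$ whose lowest homogeneous Taylor terms $p_1,\dots,p_n$ are linearly independent.

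Take $L>\max_i\deg p_i$ and put $\chi(t)=(t,t^L,\dots,t^{L^{d-1}})$. The polynomials $p_i\circ\chi$ are linearly independent and vanish at $0$. So the Wronskian of their derivatives is a non-zero polynomial. As $b\to0$, the functions $b^{-\deg p_i}F_i(b\chi(t))$ converge to $p_i(\chi(t))$ with all derivatives.

Fix a small $b>0$ and use the coordinates $x=b\chi(t)+(0,y)$. Some $t$-derivative of $\det(\partial_tf,\dots,\partial_t^nf)$ is then non-zero at the origin. By the theorems of Rolle and Fubini, this determinant is non-zero almost everywhere near the origin. A countable covering shows that almost every $x_0$ has coordinates in which it is non-zero at $x_0$.

For such an $x_0$, (A1) holds when $B$ is small. The functions in (A2) have linearly independent Taylor series in $t$ at $x_0$, so their Wronskians vanish to finite order there. By the definition of $\nu(x_0)$, the pair in (A3) can be chosen so that a component of $\nabla f_k\wedge\nabla f_{k'}$ vanishes to finite order at $x_0$.

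The spaces of frames and of subspaces are compact. So, after shrinking $B$, each of these functions has a derivative of order at most some fixed $l$ that is uniformly bounded away from zero on $3B$. Taking finite differences gives the stated suprema. ∎

From now on we fix such a cube $B$, with $f$ smooth near the closure of $3B$, and with
$$2\le\nu\le n,\qquad 7\nu\le6n+4.$$
We put $\varepsilon=1/(100n)$. In Sections 3 and 4, $Q$ is large and
$$1\le J\le Q^{2/(2n-1)},\qquad w=(QJ)^{-1/2}. \tag{2.3}$$
It follows that
$$Jw^2=Q^{-1},\qquad Jw\le Q^{-1/6},\qquad J^nw^2\le Q^{-1/(2n-1)}. \tag{2.4}$$
Implied constants may depend on $f$, $B$ and other fixed parameters, but never on $Q$ or $J$.

## 3. The generic set

**Proposition 3.1.** *There are $\eta\in(0,\varepsilon)$ and $c_1>0$ with the following property. Let $\mathfrak B\subset2B$ be a cube of side $\rho\in[Q^{-\eta},2Q^{-\eta}]$. Then there are a rational subspace $V\subset\mathbb R^n$ with $\dim V\le\nu$ and a Borel set $G\subset\mathfrak B$ with*
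$$\lambda_d(\mathfrak B\setminus G)\ll Q^{-c_1}\lambda_d(\mathfrak B)$$
*such that the statements below hold for all $z\in G$, all $Q^{-2}\le a_1\le a_2\le a_3\le1$ and any fixed $C\ge1$. Here $V_{\mathbb Z}=V\cap\mathbb Z^n$.*

* **(G1)** *Every $k\in\mathbb Z^n$ with $|k|\le J$ and $|\nabla f_k(z)|\le Jw$ lies in $V$.*
* **(G2)** *The number of non-zero $k\in V_{\mathbb Z}$ with $|k|\le CJ$ and $|\partial_t^jf_k(z)|\le CJa_j$ for $j=1,2,3$ is*
$$\ll_C Q^\varepsilon J^\nu\prod_{j\le\min\{\nu,3\}}a_j.$$
* **(G3)** *The number of non-zero $(m,k)\in\mathbb Z\times V_{\mathbb Z}$ with $|k|\le CJ$ and $|\partial_t^{j-1}(m+f_k)(z)|\le CJa_j$ for $j=1,2,3$ is*
$$\ll_C Q^\varepsilon J^{\nu+1}a_1a_2a_3.$$

*Proof.* The three statements concern vectors whose images are bounded under the maps
$$H_1(z)k=\Big(\frac{\nabla f_k(z)}{Jw},\frac kJ\Big),\qquad H_2(z)k=\Big(\Big(\frac{\partial_t^jf_k(z)}{Ja_j}\Big)_{j=1}^3,\frac kJ\Big),$$
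$$H_3(z)(m,k)=\Big(\Big(\frac{\partial_t^{j-1}(m+f_k)(z)}{Ja_j}\Big)_{j=1}^3,\frac{(m,k)}J\Big).$$
Replace the smooth functions in these maps by their Taylor polynomials of degree $\lceil4/\eta\rceil$ at the centre of $\mathfrak B$. On $\mathfrak B$, this changes the image of a real vector $v$ by $O(Q^{-2}|v|)$. That image has length at least $|v|_2/J$, so all lengths and covolumes change by a factor $1+O(Q^{-1})$. We may therefore treat each $H_i$ as a polynomial family of bounded degree, injective for all $z\in\mathbb R^d$.

*The subspace $V$.* For a rational subspace $W$, let
$$M(W)=\sup_{z\in\mathfrak B}\operatorname{covol}(H_1(z)W_{\mathbb Z}).$$
Put $R=Q^\eta$ and choose $V$ to minimise $R^{-\dim V}M(V)$. This is a Harder–Narasimhan type choice; compare [BS]. The minimum exists, since $M(W)\ge J^{-n}\operatorname{covol}(W_{\mathbb Z})$. It is at most $1$, its value at $\{0\}$.

If $\dim W>\nu$, then (2.2), (A3) and (2.4) give
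$$M(W)\gg\rho^lJ^{-n}w^{-2}\ge Q^{1/(2n-1)-l\eta}.$$
For small $\eta$ and large $Q$, this forces $M(W)>R^n$. Hence $\dim V\le\nu$.

*Proof of (G1).* We may assume that $V\ne\mathbb R^n$. Let $v_1,\dots,v_i$ be a basis of $V_{\mathbb Z}$, and define an injective map on $\mathbb R^n/V$ by
$$\widetilde H(z)k=M(V)^{-1}\,H_1(z)v_1\wedge\dots\wedge H_1(z)v_i\wedge H_1(z)k.$$
On $\mathfrak B$ we have $|\widetilde H(z)k|_2\le|H_1(z)k|_2$.

A primitive subgroup of $\mathbb Z^n/V_{\mathbb Z}$ of rank $j\ge1$ has the form $W_{\mathbb Z}/V_{\mathbb Z}$. The covolume of its image is
$$M(V)^{-j}\operatorname{covol}(H_1(z)V_{\mathbb Z})^{j-1}\operatorname{covol}(H_1(z)W_{\mathbb Z}).$$
For polynomials of bounded degree on a cube, the supremum of a product is comparable to the product of the suprema. So the supremum of this covolume is $\gg M(W)/M(V)\ge R^j$.

Apply Theorem 2.1 with $b\asymp R$ and $\theta=R^{-1/2}$. Outside a set of relative measure $O(R^{-\vartheta/2})$, we get $|H_1(z)k|_2\gg R^{1/2}$ for all $k\in\mathbb Z^n\setminus V$. This proves (G1).

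*Proof of (G2) and (G3).* Let $N=\nu$ for (G2) and $N=\nu+1$ for (G3), so that the group in question has rank at most $N$. Put $a_j=1$ for $j>3$ and $Y=\prod_{j\le N}(Ja_j)$.

For a subgroup of rank $i$, apply (2.2) and (A2) to $\min\{i,3\}$ orthonormal vectors in its span. The supremum of the covolume of its image is
$$\gg\rho^l\prod_{j\le i}(Ja_j)^{-1}\ge\rho^lY^{-i/N},$$
because the $a_j$ are non-decreasing.

Apply Theorem 2.1 with $b\asymp\rho^lY^{-1/N}$ and $\theta=\rho$. Outside a set of relative measure $O(\rho^\vartheta)$, every non-zero image vector has length $\gg\rho^{l+1}Y^{-1/N}$. By a packing argument, a ball of fixed radius about the origin then contains
$$\ll\rho^{-(l+1)N}Y\le Q^\varepsilon Y$$
non-zero image vectors, provided that $\eta$ is small.

It suffices to treat the $O(\log^3Q)$ dyadic triples $(a_1,a_2,a_3)$. Removing all the exceptional sets leaves the required set $G$. ∎

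## 4. Collisions of critical values

Fix $\mathfrak B$, $V$ and $G$ as in Proposition 3.1, and fix $y$. Put
$$T=\{t:(t,y)\in G\},\qquad g_k(t)=f_k(t,y).$$
Let $\mathcal K$ be the set of pairs $(t,k)\in T\times\mathbb Z^n$ with $0<|k|\le J$ and $|\nabla f_k(t,y)|\le Jw$. By (G1), every such $k$ lies in $V$.

Give $\mathcal K$ the product of Lebesgue measure and counting measure. Let $\mu$ be its image on $\mathbb R/\mathbb Z$ under $(t,k)\mapsto g_k(t)$. Define
$$\mathcal E(\mu)=(\mu\times\mu)\{(\theta,\theta'):\|\theta-\theta'\|\le1/Q\}.$$

**Proposition 4.1.** *If $J\le Q^{1/(2n)}$, then $\mu=0$. Otherwise, uniformly in $\mathfrak B$ and $y$,*
$$\mathcal E(\mu)\ll Q^{4\varepsilon}w^2J^{n+5/6}.$$

For the first assertion, apply (G2) with the triple $(w,1,1)$. When $J\le Q^{1/(2n)}$, the resulting bound is $Q^\varepsilon J^\nu w\le Q^{\varepsilon-1/(4n)}$. This tends to zero, so $\mathcal K$ is empty. For the rest of the section, let $J>Q^{1/(2n)}$.

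In the same way, (G2) with $(w,w,1)$ and (2.4) show that $|g_k''(t)|>Jw$ on $\mathcal K$. For dyadic $\sigma\in[w,1]$, let $\mathcal K_\sigma$ be the part of $\mathcal K$ on which
$$\sigma J/2<|g_k''(t)|\le\sigma J,$$
where the upper bound is omitted if $\sigma=1$. Let $\mu_\sigma$ be the corresponding part of $\mu$. In all cases $|g_k''(t)|\ll\sigma J$ on $\mathcal K_\sigma$.

For each $k$ we have
$$\lambda_1\{t:(t,k)\in\mathcal K_\sigma\}\ll w/\sigma. \tag{4.1}$$
Indeed, suppose that this set is non-empty. Since $Jw\to0$, the index in (A1) is at least $2$. So $g_k''$ has at most $n-2$ zeros, and $g_k'$ has at most $n-1$ intervals of monotonicity. On each of them, the conditions $|g_k'|\le Jw$ and $|g_k''|\ge\sigma J/2$ define a set of measure at most $4w/\sigma$.

Define $\tau$ and $D$ by
$$\tau=J^{-(\nu+1)/12},\qquad D=\tau^5.$$
Then $\tau\to0$ as $Q\to\infty$. By (2.3), $w\le J^{-(2n+1)/4}$. Since $(2n+1)/4\ge5(n+1)/12$ for $n\ge2$, we obtain
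$$Q^{-1}\le w\le D,\qquad Q^{-1}\le JD^2,\qquad J^{\nu+1}\tau^{12}=1. \tag{4.2}$$

We shall prove that
$$\mathcal E(\mu_\sigma)\ll Q^{3\varepsilon}w^2\big(J^\nu\tau^{-2}+\tau^{-11}\big). \tag{4.3}$$
This implies the proposition. Indeed, $\mathcal E$ is comparable to the sum of the squared masses of the arcs in a partition of $\mathbb R/\mathbb Z$ into $\lceil Q\rceil$ equal arcs. So Cauchy–Schwarz gives $\mathcal E(\mu)\ll(\log Q)^2\max_\sigma\mathcal E(\mu_\sigma)$. Moreover,
$$J^\nu\tau^{-2}=J^{(7\nu+1)/6}\le J^{n+5/6},\qquad\tau^{-11}\le J^{11(n+1)/12}\le J^{n+3/4}.$$

### 4.1 Proof of (4.3): Small second derivative

Suppose that $\sigma\le\tau^2$. By (G2) with $(w,\sigma,1)$,
$$\mu_\sigma(\mathbb R/\mathbb Z)\ll Q^\varepsilon J^\nu w\sigma. \tag{4.4}$$

Fix $\theta\in\mathbb R$, and cover $T$ by $O(\tau^{-2})$ intervals of length $\tau^2$. Let $I$ be one of them, and pick $t_0\in I\cap T$. Consider the pairs $(m,k)$, with $m\in\mathbb Z$, for which some $t\in I$ satisfies $(t,k)\in\mathcal K_\sigma$ and $|m+g_k(t)-\theta|\le1/Q$. Since $|g_k'''|\ll J$, Taylor's theorem and (4.2) give
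$$|m+g_k(t_0)-\theta|\ll J\tau^6,\qquad|g_k'(t_0)|\ll J\tau^4,\qquad|g_k''(t_0)|\ll J\tau^2.$$

The difference of two such pairs is counted by (G3) with $(\tau^6,\tau^4,\tau^2)$. Since $J^{\nu+1}\tau^{12}=1$, there are $O(Q^\varepsilon)$ pairs for each $I$. By (4.1),
$$\mu_\sigma\big([\theta-1/Q,\theta+1/Q]\big)\ll Q^\varepsilon\tau^{-2}w/\sigma.$$
Multiplying by (4.4) gives $\mathcal E(\mu_\sigma)\ll Q^{2\varepsilon}w^2J^\nu\tau^{-2}$. ∎

### 4.2 Proof of (4.3): Large second derivative

Suppose that $\sigma>\tau^2$. Put $\Delta_0=D/\sigma$, so that $\tau^5\le\Delta_0<\tau^3$.

Fix $t'\in T$. To each $(m,k,k')\in\mathbb Z\times V_{\mathbb Z}\times V_{\mathbb Z}$ attach the function
$$P(t)=m+g_k(t)-g_{k'}(t').$$
For $r\in\{2,3\}$ and $\Delta>0$, let $\Lambda_r(t,\Delta)\subset\mathbb R^{r+1}\oplus\mathbb R^{2n+1}$ be the discrete group of all vectors
$$\left(\Big(\frac{\Delta^{j-1}P^{(j)}(t)}{JD}\Big)_{j=0}^r\ ;\ \frac kJ,\ \frac{k'}J,\ \frac{g_{k'}'(t')}{JD}\right).$$
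The parameter $t$ need not lie in $T$. We shall only use values of $t$ within $O(\tau^2)$ of $T$, so all points remain in $3B$.

**Lemma 4.2.** *Let $Q^{-1}\le\Delta_-\le\Delta_+\le\tau^2$, with $\Delta_+^r\le D$. Let $I$ be an interval, and let $I^+$ be its $\Delta_+$-neighbourhood. Then*
$$\int_I\alpha(\Lambda_r(t,\Delta_-))\,dt\ll Q^{\varepsilon/2}\Big(\frac{\Delta_+}{\Delta_-}\Big)^{\kappa}\int_{I^+}\alpha(\Lambda_r(t,\Delta_+))\,dt.$$

*Proof.* For bounded $s$, Taylor's theorem gives
$$\frac{\Delta^{j-1}P^{(j)}(t+s\Delta)}{JD}=\sum_{i=j}^r\frac{s^{i-j}}{(i-j)!}\,\frac{\Delta^{i-1}P^{(i)}(t)}{JD}+O\Big(\frac{\Delta^r}{D}\cdot\frac{|k|}J\Big). \tag{4.5}$$
This also holds for real $(m,k,k')$.

Suppose that $S\Delta^r\le D$ and $0\le s\le1$. By (4.5), corresponding vectors in the spans of $\Lambda_r(t+s\Delta,\Delta/S)$ and $h_Su_s\Lambda_r(t,\Delta)$ differ by $O(|k|/J)$. Both vectors have $k/J$ among their coordinates. The two groups are therefore $K$-equivalent, with $K$ *independent of $S$*. Lemma 2.3 gives
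$$\int_0^1\Phi(\Lambda_r(t+s\Delta,\Delta/S))\,ds\le C_1S^\kappa(\log S)\,\Phi(\Lambda_r(t,\Delta)),$$
with $C_1$ independent of $S$. Integrating over $t\in I+[-\Delta,0]$, we obtain
$$\int_I\Phi(\Lambda_r(t,\Delta/S))\,dt\le C_1S^\kappa(\log S)\int_{I+[-\Delta,0]}\Phi(\Lambda_r(t,\Delta))\,dt. \tag{4.6}$$

Fix $S\ge2$ so large that $C_1\log S\le S^{\varepsilon/2}$. Apply (4.6) successively with $\Delta=S\Delta_-,S^2\Delta_-,\dots$, for as long as $\Delta\le\Delta_+/S$. The condition $S\Delta^r\le D$ holds at each step. The interval grows by at most $\Delta_+$ in total, and the product of the factors is at most $(\Delta_+/\Delta_-)^{\kappa+\varepsilon/2}$.

The scale reached is within a factor $S^2$ of $\Delta_+$. Replacing it by $\Delta_+$, and $\Phi$ by $\alpha$, costs only a constant. ∎

**Lemma 4.3.** *Let $t_0,t'\in T$, and let $I_0$ be an interval of length $O(\tau^2)$ containing $t_0$. Then*
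$$\int_{I_0}\alpha(\Lambda_2(t,\Delta_0))\,dt\ll Q^{3\varepsilon}\,\tau\,(1+J^\nu\tau^9).$$

*Proof.* First apply Lemma 4.2 with $r=2$, from $\Delta_0$ to $D^{1/2}=\tau^{5/2}$. Here $\kappa=0$.

The groups $\Lambda_2(t,D^{1/2})$ and $\Lambda_3(t,D^{1/2})$ are $O(1)$-equivalent, since the additional coordinate is $g_k'''(t)/J=O(|k|/J)$.

Next apply Lemma 4.2 with $r=3$, from $\tau^{5/2}$ to $\tau^2$. Here $\kappa=2$, which gives the factor $\tau^{-1}$.

Finally, (4.5) shows that $\Lambda_3(t,\tau^2)$ and $\Lambda_3(t_0,\tau^2)$ are $O(1)$-equivalent when $|t-t_0|\ll\tau^2$. Altogether,
$$\int_{I_0}\alpha(\Lambda_2(t,\Delta_0))\,dt\ll Q^\varepsilon\,\tau^{-1}\,\tau^2\,\alpha(\Lambda_3(t_0,\tau^2)). \tag{4.7}$$

By (2.1), it remains to count the vectors of $\Lambda_3(t_0,\tau^2)$ in the unit ball. Such a vector satisfies $|k|,|k'|\le J$, together with
$$|g_k'(t_0)|\le J\tau^5,\qquad|g_k''(t_0)|\le J\tau^3,\qquad|g_k'''(t_0)|\le J\tau, \tag{4.8}$$
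$$|m+g_k(t_0)-g_{k'}(t')|\le J\tau^7,\qquad|g_{k'}'(t')|\le J\tau^5. \tag{4.9}$$

By (G2) at $(t_0,y)$, the number of $k$ satisfying (4.8) is $\ll Q^\varepsilon(1+J^\nu\tau^9)$ if $\nu\ge3$. The same bound holds if $\nu=2$, since then $J^2\tau^8=1$.

Now fix $k$. The difference of two solutions $(m,-k')$ of (4.9) is counted by (G3) at $(t',y)$ with $(\tau^7,\tau^5,1)$. Since $J^{\nu+1}\tau^{12}=1$, there are $O(Q^\varepsilon)$ solutions.

Hence $\alpha(\Lambda_3(t_0,\tau^2))\ll Q^{2\varepsilon}(1+J^\nu\tau^9)$, and (4.7) completes the proof. ∎

We can now prove (4.3). Partition the line into intervals of length $\Delta_0$, and let $\mathcal I$ be the family of those that meet $T$. If $t\in I\in\mathcal I$ and $(t,k)\in\mathcal K_\sigma$, then, for all $s\in I$,
$$|g_k''(s)|\ll J\sigma=JD/\Delta_0,\qquad|g_k'(s)|\ll JD,\qquad|g_k(s)-g_k(t)|\ll JD\Delta_0. \tag{4.10}$$
Here we used $\Delta_0\le\sigma$ and $w\le D$.

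Fix $I'\in\mathcal I$, and choose $t'\in I'\cap T$ to define the groups $\Lambda_r$. Let $I\in\mathcal I$. Suppose that $(t_1,k),(t_2,k')\in\mathcal K_\sigma$, with $t_1\in I$ and $t_2\in I'$, and that
$$|m+g_k(t_1)-g_{k'}(t_2)|\le1/Q$$
for some integer $m$. By (4.2), $1/Q\le JD\Delta_0$. So (4.10) shows that $(m,k,k')$ gives a vector of bounded length in $\Lambda_2(s,\Delta_0)$ for *every* $s\in I$.

By (2.1), the number of pairs $(k,k')$ arising in this way is
$$\ll\Delta_0^{-1}\int_I\alpha(\Lambda_2(s,\Delta_0))\,ds.$$
By (4.1), each contributes $O(w^2/\sigma^2)$ to $\mathcal E(\mu_\sigma)$.

The union of the intervals $I\in\mathcal I$ is covered by $O(\tau^{-2})$ intervals $I_0$ as in Lemma 4.3. There are $O(\Delta_0^{-1})$ choices of $I'$. Since $\sigma\Delta_0=\tau^5$, we conclude that
$$\mathcal E(\mu_\sigma)\ll\frac{w^2}{\sigma^2\Delta_0^2}\,\tau^{-2}\,Q^{3\varepsilon}\tau\,(1+J^\nu\tau^9)=Q^{3\varepsilon}w^2\big(\tau^{-11}+J^\nu\tau^{-2}\big).$$
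This proves (4.3), and with it Proposition 4.1. ∎

## 5. Proof of Theorem 1.3: Arbitrary sets of denominators

A smooth change of coordinates locally changes measures by a bounded factor, so we work on the cube $B$ of Lemma 2.4. The statement is trivial if $Q$ is bounded or $\delta\ge1$.

We may also assume that $\delta\ge\delta_0:=Q^{-2/(2n-1)}$. Indeed, the sets $E_q(\delta)$ increase with $\delta$, and $\delta_0^n\#\mathcal S\ll Q^{-1/(2n-1)}$. Thus $J=1/\delta$ satisfies (2.3).

Partition $2B$ into $O(Q^{d\eta})$ cubes $\mathfrak B$ as in Proposition 3.1, and let $\mathcal G$ be the union of their generic sets. Put $A=B\cap\bigcup_{q\in\mathcal S}E_q(\delta)$. Then
$$\lambda_d(A)=\int_{2B}\int_{|u|\le1/2}\mathbf 1_A(z+wu)\,du\,dz\le O(Q^{-c_1})+\sum_{q\in\mathcal S}\int_{\mathcal G}I_q(z)\,dz, \tag{5.1}$$
where
$$I_q(z)=\int_{|u|\le1}\mathbf 1_{E_q(\delta)}\big(z+(Q/q)wu\big)\,du.$$
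The rescaling by $Q/q\in[1/2,1]$ will make the Fourier coefficients below independent of $q$. Since $Qw^2=\delta$, we have
$$qf\big(z+(Q/q)wu\big)=qf(z)+Qw\,df(z)u+O(\delta)\qquad(|u|\le1). \tag{5.2}$$

Let $C_0\ge2$ be a large constant. For each dimension $j$, fix a Schwartz function $\varphi_j\ge0$ on $\mathbb R^j$ such that $\varphi_j\ge1$ on $[-C_0,C_0]^j$ and $\widehat\varphi_j$ is supported in $[-1,1]^j$. Write $e(\theta)=e^{2\pi i\theta}$. By (5.2) and Poisson summation,
$$I_q(z)\le\int\varphi_d(u)\sum_{p\in\mathbb Z^n}\varphi_n\Big(\frac{qf(z)+Qw\,df(z)u-\gamma-p}{\delta}\Big)du=\delta^n\sum_{k\in\mathbb Z^n}b(z,k)\,e(qf_k(z)),$$
where
$$b(z,k)=\widehat\varphi_n(\delta k)\,\widehat\varphi_d\big(-Qw\nabla f_k(z)\big)\,e(-k\cdot\gamma).$$
These coefficients are bounded. They vanish unless $|k|\le J$ and $|\nabla f_k(z)|\le(Qw)^{-1}=Jw$. The term $k=0$ contributes $O(\delta^n\#\mathcal S)$ to (5.1).

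For the remaining terms, fix $\mathfrak B$ and $y$, and use the notation of Section 4. Put
$$F(q)=\sum_{k\ne0}\int_Tb((t,y),k)\,e(qg_k(t))\,dt.$$
Then $F(q)=\int e(q\theta)\,d\mu'(\theta)$ for a complex measure $\mu'$, independent of $q$, whose total variation is at most a constant multiple of $\mu$. By Poisson summation,
$$\Big|\sum_{q\in\mathbb Z}\varphi_1(q/Q)e(q\theta)\Big|\ll Q\,\mathbf 1_{\|\theta\|\le1/Q}.$$
Expanding the square therefore gives the large sieve inequality
$$\sum_{q\in\mathcal S}|F(q)|^2\le\sum_{q\in\mathbb Z}\varphi_1(q/Q)|F(q)|^2\ll Q\,\mathcal E(\mu).$$

If $J\le Q^{1/(2n)}$, then $F=0$ by Proposition 4.1, and we are done. Otherwise, Proposition 4.1 and Cauchy–Schwarz give
$$\sum_{q\in\mathcal S}|F(q)|\ll(\#\mathcal S)^{1/2}\big(Q^{4\varepsilon}J^{n-1/6}\big)^{1/2}.$$
For each cube, $y$ ranges over a set of measure $O(Q^{-(d-1)\eta})$. So the total contribution of the non-zero frequencies to (5.1) is
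$$\ll Q^\eta\big(\delta^n\#\mathcal S\big)^{1/2}\big(Q^{4\varepsilon}J^{-1/6}\big)^{1/2}\le\delta^n\#\mathcal S+Q^{6\varepsilon-1/(12n)}.$$
The last exponent is negative, since $\varepsilon=1/(100n)$. This proves Theorem 1.3. ∎

### 5.1 Proof of Corollary 1.4 and Theorem 1.1

Since $2(d-s)<c<1$ and $n\ge2$, the series in Corollary 1.4 converges for the function $1/q$. We may therefore replace $\psi(q)$ by $\max\{\psi(q),1/q\}$. Convergence also gives $\psi(q)\le1$ for large $q$.

Fix a compact set $B'\subset B$. For large dyadic $Q$ and dyadic $\delta\in[1/(2Q),1]$, let
$$\mathcal S=\{Q\le q<2Q:\ \delta/2<\psi(q)\le\delta\}.$$
Choose a maximal $\delta/Q$-separated subset of $B'\cap\bigcup_{q\in\mathcal S}E_q(\delta)$. The balls of radius $\delta/(2Q)$ about its points are disjoint. They lie in $B\cap\bigcup_{q\in\mathcal S}E_q(C\delta)$ for a constant $C$.

By Theorem 1.3, the set $B'\cap\bigcup_{q\in\mathcal S}E_q(\delta)$ is therefore covered by
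$$\ll(Q/\delta)^d\big(\delta^n\#\mathcal S+Q^{-c}\big)$$
balls of radius $\delta/Q$. The sum of the $s$-th powers of their radii is
$$\ll\sum_{q\in\mathcal S}q^{d-s}\psi(q)^{n-d+s}+Q^{2(d-s)-c}.$$

There are $O(\log Q)$ values of $\delta$ for each $Q$, so the sum over all $Q$ and $\delta$ converges. Every $x\in B'$ with $f(x)\in W_n(\psi,\gamma)$ lies in these balls for infinitely many $Q$. Hence such $x$ form an $\mathcal H^s$-null set. Exhausting $B$ by compact sets proves Corollary 1.4.

Countably many of the neighbourhoods $B$ cover almost all of $U$. The case $s=d$ therefore gives Theorem 1.1. ∎

## 6. Future development

The condition $7\nu\le6n+4$ was used only to compare the exponent $\nu+(\nu+1)/6$ in (4.3) with $n+1$. If critical values were spaced like random points, no such condition would be needed. This suggests the following statement, which we have not proved. Its first open case is that of curves in $\mathbb R^5$.

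**Conjecture 6.1.** *Every smooth non-degenerate submanifold of $\mathbb R^n$ is of strong Khintchine type for convergence.*

The divergence case without monotonicity, called the Duffin–Schaeffer conjecture for manifolds in [Hu], is not addressed here. It would require control of the overlaps between the sets $E_q(\delta)$ for different denominators, which Proposition 4.1 does not provide.

## References

[Be] V. Beresnevich, *Rational points near manifolds and metric Diophantine approximation*, Ann. of Math. 175 (2012).

[BD] V. Beresnevich, S. Datta, *Rational points near manifolds and Khintchine theorem*, arXiv:2505.01227.

[BDV] V. Beresnevich, D. Dickinson, S. Velani, *Diophantine approximation on planar curves and the distribution of rational points*, Ann. of Math. 166 (2007).

[BVVZ] V. Beresnevich, R. C. Vaughan, S. Velani, E. Zorin, *Diophantine approximation on manifolds and the distribution of rational points: contributions to the convergence theory*, arXiv:1506.09049.

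[BY] V. Beresnevich, L. Yang, *Khintchine's theorem and Diophantine approximation on manifolds*, Acta Math. 231 (2023).

[BKM] V. Bernik, D. Kleinbock, G. A. Margulis, *Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions*, Int. Math. Res. Not. (2001).

[BS] E. Breuillard, N. de Saxcé, *A subspace theorem for manifolds*, J. Eur. Math. Soc.

[DRV] M. M. Dodson, B. P. Rynne, J. A. G. Vickers, *Khintchine-type theorems on manifolds*, Acta Arith. 57 (1991).

[EMM] A. Eskin, G. A. Margulis, S. Mozes, *Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture*, Ann. of Math. 147 (1998).

[GK] M. Gravgaard, S. Kristensen, *Quantitative Khintchine on the parabola with non-monotonic approximation functions*, arXiv:2608.04878.

[Hu] J.-J. Huang, *Diophantine approximation on the parabola with non-monotonic approximation functions*, arXiv:1802.00525.

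[Ji] Z. Jiang, *Affine coordinate subspaces and strong Khintchine convergence*, arXiv:2610.09017.

[KM] D. Kleinbock, G. A. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

[RSS] F. A. Ramírez, D. Simmons, F. Süess, *Rational approximation of affine coordinate subspaces of Euclidean space*, arXiv:1510.05012.

[SST] D. Schindler, R. Srivastava, N. Technau, *Rational points near manifolds, homogeneous dynamics, and oscillatory integrals*, preprint (2023).

[Si] D. Simmons, *Some manifolds of Khinchin type for convergence*, arXiv:1602.01727.

[Su] F. Süess, *Simultaneous Diophantine approximation on affine subspaces and Dirichlet improvability*, thesis, University of York (2017), arXiv:1711.08288.

[VV] R. C. Vaughan, S. Velani, *Diophantine approximation on planar curves: the convergence theory*, Invent. Math. 166 (2006).
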